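\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\mc}{\mathcal}
\newcommand{\T}{\mathsf T}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\We}{{\textstyle\bigwedge}}
\newcommand{\coeff}{\operatorname{coeff}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title[Generic Newton polygons of curves]
{Generic Newton polygons of curves via skew-symmetric solutions modulo $p^s$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Newton polygons; $p$-rank strata; abelian covers; Gauss--Manin connection; Dwork-type congruences}
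\subjclass[2020]{14H10, 14F30, 11G20}

\begin{abstract}
We determine the generic Newton polygon and the generic $a$-number on every component of every $p$-rank stratum of the moduli space of curves, for all genera and all primes. For odd $p$ we do the same for hyperelliptic curves. In particular, a smooth curve of genus $g$ with slopes $1/g$ and $(g-1)/g$ exists for all $g\geq2$ and all $p$. We also prove that every abelian cover of degree prime to $p$ of a generic pointed curve is $\mu$-ordinary. The proofs use a sequence of skew-symmetric solutions of the Gauss--Manin equations modulo $p^s$. For covers of the line this sequence is given by explicit polynomials, which satisfy Dwork-type congruences.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $Y$ be a smooth projective curve of genus $g$ over an algebraically closed field $k$ of characteristic $p>0$. The Frobenius operator on $H^1_{\rm cris}(Y)$ has slopes $\la_1\leq\dots\leq\la_{2g}$, which form the {\it Newton polygon} of $Y$. The multiplicity $f$ of the slope $0$ is the {\it $p$-rank}. The dimension of the space of exact holomorphic differentials on $Y$ is the {\it $a$-number}.

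Let $\mc M_g^f$ be the locus of curves of $p$-rank $f$ in the moduli space $\mc M_g$, $g\geq2$. By Faber and van der Geer \cite{FvdG04}, it is nonempty and of pure codimension
$$
c=g-f.
$$
For odd $p$, Glass and Pries \cite{GP05} proved the same for the locus $\mc H_g^f$ in the moduli space $\mc H_g$ of hyperelliptic curves.

A general principally polarized abelian variety of $p$-rank $f<g$ has $a$-number $1$, see \cite{Oor00}. For $c\geq2$ its slopes are
\begin{equation}\label{slopes}
\underbrace{0,\dots,0}_{f},\quad
\underbrace{\tfrac1c,\dots,\tfrac1c}_{c},\quad
\underbrace{\tfrac{c-1}c,\dots,\tfrac{c-1}c}_{c},\quad
\underbrace{1,\dots,1}_{f}.
\end{equation}
For $c=1$ the two middle slopes in \eqref{slopes} are to be read as $\frac12,\frac12$. Whether the same holds for curves is an open problem discussed by Achter and Pries \cite{AP14}, see also the survey \cite{Pri19}.

\subsection{}
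Our main result solves this problem.

\begin{thm}[Theorem \ref{prankthm}]
Let $g\geq 2$ and $0\leq f<g$. For every $p$, the generic point of every irreducible component of $\mc M_g^f$ has $a$-number $1$ and slopes \eqref{slopes}. For odd $p$, the same holds for every component of $\mc H_g^f$.
\end{thm}

For $\mc M_g^f$ this was known when $c\leq3$ \cite{Pri09,AP14}. For $c=4$, the polygon \eqref{slopes} was shown in \cite{AP14} to occur on some component. For $c\geq5$, to our knowledge, even the existence of one smooth curve with slopes \eqref{slopes} was known only in special cases.

\subsection{}
The same method applies to a second problem. Let $G$ be a finite abelian group of order prime to $p$, and let $Y\to X$ be a connected $G$-cover, unramified outside marked points $x_1,\dots,x_n$. For a character $\chi$ of $G$ put $\ell(\chi)=\dim H^1(Y,\mc O_Y)_\chi$. Fix $\nu\geq1$ such that $\chi^{p^\nu}=\chi$ for all $\chi$. The Newton polygon of the $\chi$-part of the cohomology lies on or above the polygon with slopes
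\begin{equation}\label{mu}
\mu_b(\chi)=\frac1\nu\,\#\big\{0\leq t<\nu\ :\ \ell(\chi^{p^t})<b\big\},
\qquad 1\leq b\leq \ell(\chi)+\ell(\chi^{-1}).
\end{equation}
The cover is called {\it $\mu$-ordinary} if the two polygons coincide for all $\chi$.

\begin{thm}[Theorem \ref{coverthm}]
If the pointed curve $(X,x_1,\dots,x_n)$ is generic, then $Y$ is $\mu$-ordinary.
\end{thm}

There is no condition here on $n$, on the genus of $X$, or on the size of $p$. The closest earlier result known to us is due to Lin, Mantovan and Singal \cite{LMS24}, who treat $X=\mathbb P^1$, $n\leq5$ and large $p$. Li, Mantovan, Pries and Tang \cite{LMPT22} obtained infinite series of $\mu$-ordinary families by clutching. Bouw \cite{Bou01} computed the generic $p$-rank for large $p$. The cases in which the predicted polygon is ordinary were studied by Nakajima \cite{Nak83} and Yang \cite{Yan21}.

\subsection{}
The method has a parallel in the paper of Smirnov and Varchenko \cite{SV23} on the vertex function of $T^*{\rm Gr}(k,n)$. They multiply a symmetric polynomial by a Vandermonde determinant and take one coefficient $\T_s(z)$ of the product. Two features of their construction have counterparts here. Skew-symmetry makes it possible to follow a single sequence instead of a whole Hasse--Witt matrix. And the $s$-th member of the sequence solves a differential equation modulo $p^s$.

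We use similar features to control slopes. The skew-symmetric part of the cohomology of $Y^r$ contains $\We^rH^1(Y)$. In this module we follow the Frobenius iterates $F^sw$ of one decomposable vector $w$. The rate at which they become divisible by $p$ bounds $\la_1+\dots+\la_r$. On the other hand, $F^sw$ solves the Gauss--Manin equations modulo $p^s$. While the divisibility stays below the precision of this congruence, we can divide and obtain a nonzero solution modulo $p$. Such a solution can meet the Hodge filtration only in a restricted way, and this bounds the divisibility at the next step.

For covers of the line the sequence is given by polynomials of the same shape as in \cite{SV23}. They are now divisible by growing powers of $p$, which we determine exactly.

\begin{thm}[Theorem \ref{dworkthm}]
The polynomials $\T_s(z)$ defined by \eqref{defT} have the form $p^{sE}\,\widetilde\T_s(z)$, where $E$ is explicit and $\widetilde \T_s\in\Z[z]$ is nonzero modulo $p$. With $q=p^\nu$,
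$$
\frac{\widetilde\T_{s+1}(z)}{\widetilde\T_s(z^q)}\equiv\frac{\widetilde\T_{s}(z)}{\widetilde\T_{s-1}(z^q)}\mod p^s,\qquad s\geq1.
$$
\end{thm}

\subsection{}
Several other ingredients have a history. Igusa \cite{Igu58} used a differential equation to study a Hasse invariant. Katz \cite{Kat72} and Ogus \cite{Ogu78} played the flatness of the conjugate filtration against the Kodaira--Spencer map, and Varchenko and Vologodsky \cite{VV24} applied this to the KZ equations modulo $p$. Exterior powers are a standard tool for slopes \cite{Kat79}, and Goldring and Nicole \cite{GN17} use them to define $\mu$-ordinary Hasse invariants. The deformations in Lemma \ref{isolem} are infinitesimal isoperiodic deformations, cf.\ \cite{McM14}. For $E=0$, the congruences above belong to the unit-root theory of \cite{Kat85,BV21,VZ24}.

We do not decide which Newton polygons other than the generic ones occur for Jacobians, nor whether the $p$-rank strata are irreducible.

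\section{Cohomology of families of curves}

\subsection{Versal families}
Let $G$ be a finite abelian group of order prime to $p$, possibly trivial. Consider a family of smooth projective connected curves $Y_y$ with a faithful action of $G$ over a smooth $k$-scheme $S$. We call it {\it versal} if the Kodaira--Spencer map
$$
\kappa:T_yS\to H^1(Y_y,T_{Y_y})^G
$$
is surjective for all $y\in S(k)$. By Serre duality, its transpose is then an embedding
\begin{equation}\label{embed}
H^0(Y_y,\Omega^{\otimes2})^G\subset T_y^*S .
\end{equation}

\'Etale charts of $\mc M_g$ are versal with $G=1$. For odd $p$, \'etale charts of $\mc H_g$ are versal with $G=\Z/2$. A family of $G$-covers $Y\to X$ of pointed curves is versal if the map from $S$ to the moduli stack of the pointed curves $X$ is smooth. Indeed, the $G$-invariant vector fields on $Y$ are the vector fields on $X$ which vanish at the branch points. Every cover belongs to such a family \cite{BR11}.

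\subsection{Frobenius and the Gauss--Manin connection}\label{crystal}
Now take any family of curves with $G$-action over a smooth connected affine scheme $Z$. Lift $Z$ to a $p$-adically complete smooth $W(k)$-algebra $R$, lift the Frobenius map to $\sigma:R\to R$, and lift the family to $R$. The last step is possible because tame actions on curves have unobstructed deformations.

Let $H$ be the first de Rham cohomology of the lifted family. It contains the module $C$ of holomorphic differentials, and $Q=H/C$ is $H^1(\mc O)$. The module $H$ carries the Gauss--Manin connection $\nabla$, the cup product $\langle\,,\rangle$ and the $\sigma$-linear crystalline Frobenius $F$. A bar will denote reduction modulo $p$. We use the following standard facts, see \cite{BO78,Kat72}.

\begin{enumerate}
\item[(F1)] The cup product is perfect, alternating and flat. The submodule $C$ is Lagrangian, and $\langle Fa,Fb\rangle=p\,\sigma\langle a,b\rangle$.
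\item[(F2)] We have $\nabla\circ F=(F\otimes d\sigma)\circ\nabla$, and $d\sigma$ is divisible by $p$.
\item[(F3)] If $v_1,\dots,v_{2g}$ is a local basis of $H$ whose last $g$ elements span $C$, then $Fv_1,\dots,Fv_g,\ p^{-1}Fv_{g+1},\dots,p^{-1}Fv_{2g}$ is also a basis.
\item[(F4)] For sections $a,b$ of $\bar C$ and a tangent vector $\partial$, the number $\langle\nabla_\partial a,b\rangle$ is, up to sign, the Serre pairing of $\kappa(\partial)$ with the quadratic differential $ab$.
\end{enumerate}

A subbundle of $\bar H$ is called {\it flat} if it is stable under $\nabla$. The subbundle $D$ spanned by $F\bar H$ is flat and Lagrangian. At a closed point, $D\cap\bar C$ is the space of exact holomorphic differentials.

\subsection{Slopes}
The modules $H,C,Q$ split according to the characters $\chi:G\to W(k)^\times$. The operator $F$ maps $H_\chi$ to $H_{\chi^p}$. The cup product pairs $H_\chi$ with $H_{\chi^{-1}}$, and the annihilator of $C_\chi$ is $C_{\chi^{-1}}$. Put $\ell(\chi)=\rk Q_\chi$ and
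$$
\ep_s(r)=\sum_{t=0}^{s-1}\max\big(0,\,r-\ell(\chi^{p^t})\big).
$$
By (F3),
\begin{equation}\label{hodge}
F^s\big(\We^rH_\chi\big)\subset p^{\ep_s(r)}\,\We^rH_{\chi^{p^s}} .
\end{equation}

At a geometric point of $Z$, let $\la_1(\chi)\leq\la_2(\chi)\leq\dots$ be the slopes of $F^\nu$ on $H_\chi$, divided by $\nu$. They do not change if $\chi$ is replaced by $\chi^p$. Taken over all $\chi$, they are the slopes of the curve. The smallest slope on $\We^rH_\chi$ is $\la_1(\chi)+\dots+\la_r(\chi)$, so \eqref{hodge} gives
\begin{equation}\label{lower}
\la_1(\chi)+\dots+\la_r(\chi)\ \geq\ \ep_\nu(r)/\nu\ =\ \mu_1(\chi)+\dots+\mu_r(\chi).
\end{equation}
Conversely, let $w$ be a nonzero element of $\We^rH_\chi$ at that point, and let $p^{e_s}$ be the exact power of $p$ dividing $F^sw$. The Dieudonn\'e--Manin classification gives
\begin{equation}\label{upper}
\la_1(\chi)+\dots+\la_r(\chi)\ \leq\ \liminf_{s\to\infty}\ e_s/s .
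\end{equation}
The slopes at the generic point of $Z$ are attained on a dense open subset. For these facts see \cite{Kat79}.

\section{Skew-symmetric solutions modulo $p^s$}

\subsection{The sequence of solutions}\label{sequence}
In this subsection we replace $R$ by the completion of its localization at the prime ideal $(p)$. This is a discrete valuation ring with residue field $k(Z)$, and $\sigma$, $\nabla$, $F$ extend to it.

Let $L\subset H_\chi$ be a direct summand of rank $r$, and let $w$ generate $\We^rL$. Let $L_s\subset H_{\chi^{p^s}}$ be the saturation of the span of $F^sL$, and put $U_s=\bar L_s$. Then
$$
F^sw=p^{e_s}w_s ,
$$
where $w_s$ generates $\We^rL_s$ and $e_0=0$.

\begin{lem}\label{seqlem}
For every $s\geq0$:
\begin{enumerate}
\item[(a)] $e_{s+1}-e_s=\dim\,(U_s\cap\bar C)$;
\item[(b)] if $e_s<s+\ep_s(r)$, then $U_s$ is flat.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $j=\dim(U_s\cap\bar C)$. Write $w_s=u_1\wedge\dots\wedge u_r$ so that $\bar u_1,\dots,\bar u_j$ span $U_s\cap\bar C$. For $i\leq j$ we have $u_i=a_i+pb_i$ with $a_i\in C$, so that
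$$
p^{-1}Fu_i=p^{-1}Fa_i+Fb_i .
$$
By (F3), the reductions of these $j$ vectors are linearly independent modulo $D$. The vectors $\bar u_{j+1},\dots,\bar u_r$ are independent modulo $\bar C$. Hence, again by (F3), their images under $F$ are independent elements of $D$. Thus $p^{-j}Fw_s$ is integral and nonzero modulo $p$.

(b) By (F2) and \eqref{hodge},
$$
\nabla(F^sw)\equiv0\mod p^{s+\ep_s(r)} .
$$
After division by $p^{e_s}$ we get $\nabla\bar w_s=0$. The space $U_s$ consists of the vectors $v$ with $v\wedge\bar w_s=0$. Differentiating this equation gives $\nabla v\wedge\bar w_s=0$.
\end{proof}

\subsection{Solutions modulo $p$ and the Hodge filtration}
Let $Z$ be a smooth irreducible locally closed subvariety in the base $S$ of a versal family. Let $N_y\subset T^*_yS$ be its conormal space at $y$.

\begin{lem}\label{conormal}
Let $U\subset\bar H_\chi$ be a flat subbundle of rank $r$ over $Z$. At a general point $y\in Z(k)$ put
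$$
A=U\cap\bar C_\chi,\qquad B=U^\perp\cap\bar C_{\chi^{-1}} .
$$
Then $\dim A-\dim B=r-\ell(\chi)$, and $ab\in N_y$ for all $a\in A$, $b\in B$. If $A$ and $B$ are both nonzero, then
\begin{equation}\label{hopf}
\dim A+\dim B-1\ \leq\ \operatorname{codim}Z .
\end{equation}
\end{lem}

\begin{proof}
The space $B$ is the annihilator of $U+\bar C_\chi$, which gives the first formula.

Near a general point, $A$ and $B$ are subbundles over $Z$. Let $a,b$ be sections of them, and let $\partial$ be tangent to $Z$. Then $\nabla_\partial a$ lies in $U$, so $\langle\nabla_\partial a,b\rangle=0$. By (F4), the invariant quadratic differential $ab$, viewed as a covector by \eqref{embed}, annihilates $T_yZ$.

Finally, fix a point of the curve $Y_y$. The orders of vanishing at this point of the nonzero elements of $A$ form a set of $\dim A$ integers, and likewise for $B$. The sum of these two sets has at least $\dim A+\dim B-1$ elements. So the products $ab$ span a subspace of $N_y$ of at least that dimension.
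\end{proof}

\section{The $p$-rank strata}

\subsection{The generic polygon}

\begin{thm}\label{prankthm}
Let $g\geq2$ and $0\leq f<g$. The generic point of every irreducible component of $\mc M_g^f$ has $a$-number $1$ and slopes \eqref{slopes}. If $p$ is odd, the same holds for $\mc H_g^f$.
\end{thm}

The strata are nonempty, so we obtain the following existence statement.

\begin{cor}
For every $p$ and every $g\geq2$ there is a smooth curve of genus $g$ over $\overline{\F}_p$ with $a$-number $1$ and with slopes $1/g$ and $(g-1)/g$. If $p$ is odd, it can be chosen hyperelliptic.
\end{cor}

\begin{rem}
The restriction on $p$ in the hyperelliptic case is necessary. In characteristic $2$, every hyperelliptic curve of $2$-rank $0$ has $a$-number $\lfloor (g+1)/2\rfloor$, see \cite{EP13}.
\end{rem}

Until the end of this section, $S$ is an \'etale chart of $\mc M_g$ or of $\mc H_g$. In the second case $p$ is odd and $\iota$ denotes the hyperelliptic involution. In both cases $H=H_\chi$ for a single character $\chi=\chi^{-1}=\chi^p$, and $\ell(\chi)=g$.

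Let $Z\subset S$ be a smooth affine dense open subset of a component of the $p$-rank $f$ stratum. It has codimension $c=g-f$ by \cite{FvdG04,GP05}. We shrink $Z$ whenever convenient, and denote the family of curves over it by $\mc Y\to Z$.

\subsection{The conormal space}

\begin{lem}\label{ulem}
After shrinking $Z$, there is a flat subbundle $U\subset D$ such that $U\cap\bar C$ is a line bundle. If $u$ generates this line bundle, then
\begin{equation}\label{Nu}
N_y\subset u\cdot H^0(Y_y,\Omega)\qquad\text{for all }y\in Z(k).
\end{equation}
\end{lem}

\begin{proof}
Let $D_i$ be spanned by $F^i\bar H$. We may assume that all $D_i$ and $D_i\cap\bar C$ are subbundles. The $D_i$ are flat by (F2). They decrease from $D_1=D$ to a bundle of rank $f<g$, and by (F3)
$$
\rk D_{i+1}=\rk D_i-\rk\,(D_i\cap\bar C).
$$
Let $i\geq1$ be the last index with $D_i\cap\bar C\neq0$, and put $U=D_i$. Then $\rk D_{i+1}=f$. So, in the notation of Lemma \ref{conormal}, $\rk U=f+\dim A$, and hence $\dim B=c$.

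Inequality \eqref{hopf} now forces $\dim A=1$. The space $uB$ lies in $N_y$ and has dimension $c$, so it equals $N_y$.
\end{proof}

Note that the differential $u$ is exact on every fibre, since it lies in $D$.

\begin{example}
If $c=1$, then $Z$ is a component of the zero divisor of the Hasse--Witt determinant. In this case $U=D$, and the conormal line is spanned by $u^2$.
\end{example}

\subsection{Deformations of the differential $u$}
Fix $y\in Z(k)$ and write $Y=Y_y$. Let $V\subset Y$ be a $G$-stable affine open set containing the zeros of $u$, and let $V'$ be the complement of these zeros. It is affine, since $g\geq 2$.

A {\it lift} of a vector $\partial\in T_yZ$ over $V$ is a derivation $\delta:\mc O_{\mc Y}|_V\to\mc O_V$ which induces $\partial$ on functions from $Z$. If $x$ is a local coordinate along the fibres and $u=\gamma\,dx$, then the Lie derivative of $u$ is
$$
\mc L_\delta u=(\delta\gamma)\,dx+\gamma\,d(\delta x).
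$$

\begin{lem}\label{isolem}
Let $\psi$ be a regular function on $V$, with $\iota^*\psi=-\psi$ in the hyperelliptic case. Then there are a vector $\partial\in T_yZ$ and a lift $\delta$ of it over $V$ such that $\mc L_\delta u-d\psi$ is a constant multiple of $u$. In particular, in a local coordinate on $V$,
\begin{equation}\label{iso}
\delta\gamma\equiv \frac{d\psi}{dx}\mod\gamma .
\end{equation}
\end{lem}

\begin{proof}
Let $\theta=\psi/u$ be the vector field on $V\cap V'$ whose contraction with $u$ is $\psi$. It is $G$-invariant. By versality, its class in $H^1(Y,T_Y)$ equals $\kappa(\partial)$ for some $\partial\in T_yS$.

For a holomorphic differential $b$, the product of $\theta$ and $ub$ is $\psi b$. This form is regular on $V$, so its class in $H^1(Y,\Omega)$ is zero. By \eqref{Nu}, the vector $\partial$ annihilates $N_y$. Hence it is tangent to $Z$.

Choose lifts $\delta$ and $\delta'$ of $\partial$ over $V$ and $V'$. Their difference represents $\kappa(\partial)$. After adding regular vector fields on $V$ and $V'$, we may assume that $\delta-\delta'=\theta$. By the formula of Katz and Oda \cite{KO68}, the class $\nabla_\partial u$ is represented by the \v Cech--de Rham cocycle
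$$
(\psi;\ \mc L_\delta u,\ \mc L_{\delta'}u).
$$
Subtract the coboundary $(\psi;\,d\psi,\,0)$. We find that $\nabla_\partial u$ is the class of a holomorphic differential which equals $\mc L_\delta u-d\psi$ on $V$. This class also lies in $U$, because $U$ is flat. So it lies in $U\cap\bar C=k\,u$.
\end{proof}

\begin{lem}\label{zerolem}
On a general fibre, the divisor of $u$ is reduced if $p$ is odd, and is twice a reduced divisor if $p=2$.
\end{lem}

\begin{proof}
Let $p$ be odd, and suppose that $u$ has a multiple zero on a dense set of fibres. The locus of multiple zeros then contains a prime divisor $\Sigma\subset\mc Y$ which dominates $Z$. Let $P$ be a general point of $\Sigma$ and $y$ its image in $Z$. Near $P$ write $u=\gamma\,dx$ with $x(P)=0$, and denote $\partial/\partial x$ by a prime.

Both $\gamma$ and $\gamma'$ vanish on $\Sigma$. Near $P$, the function $\gamma$ is a unit times a power of a local equation of $\Sigma$. So there are two cases:
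\begin{enumerate}
\item[(i)] $\gamma$ vanishes to order at least two along $\Sigma$;
\item[(ii)] $\gamma$ is a local equation of $\Sigma$, and $\gamma'=\beta\gamma$ for a regular function $\beta$.
\end{enumerate}

Take any $\psi$ and the corresponding $\delta$ from Lemma \ref{isolem}. On the fibre, $\gamma$ is divisible by $x^2$. Hence \eqref{iso} gives
$$
\psi'(P)=(\delta\gamma)(P),\qquad \psi''(P)=(\delta\gamma)'(P).
$$
In case (i) we conclude that $\psi'(P)=0$. In case (ii) we use the identity $(\delta\gamma)'=\delta(\gamma')+(\delta x)'\gamma'$ and conclude that $\psi''(P)=\beta(P)\psi'(P)$.

Unless we are in the hyperelliptic case and $\iota P=P$, the $2$-jet of $\psi$ at $P$ can be prescribed arbitrarily. Since $p$ is odd, both conclusions are then false for a suitable $\psi$.

If $\iota P=P$, then $\Sigma$ is a component of the divisor of Weierstrass points, because $P$ is general. This divisor is \'etale over $Z$, which excludes (ii). Case (i) is excluded because an anti-invariant function $\psi$ can have $\psi'(P)\neq0$.

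Now let $p=2$, so that $G=1$. Second derivatives vanish in characteristic $2$, and $u$ is exact on each fibre. Hence $\gamma'=0$. Thus $\gamma$ is a function on the relative Frobenius twist $\mc Y^{(2)}$, on which $X=x^2$ is a coordinate along the fibres. These local functions define a divisor on $\mc Y^{(2)}$ whose pull-back is $\dv u$. We must show that its general fibre is reduced.

The functions $\delta\gamma$ and $\psi'$ also come from $Y^{(2)}$, so \eqref{iso} is a congruence on that curve. Moreover, $\delta X=0$. We may therefore repeat the argument on $\mc Y^{(2)}$, with $X$ in place of $x$. If the general fibre is not reduced, we find a point $P$ at which either $\psi'(P)=0$ for all $\psi$, or
$$
\frac{d\psi'}{dX}(P)=\beta(P)\,\psi'(P)\qquad\text{for all }\psi .
$$
The first statement fails for $\psi\equiv x$, and the second fails for $\psi\equiv x^3$, modulo $x^4$.
\end{proof}

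\begin{prop}\label{lagr}
Let $U'\subset\bar H$ be a flat Lagrangian subbundle over a dense open subset of $Z$. Then $\dim(U'\cap\bar C)\leq1$ at a general point.
\end{prop}

\begin{proof}
Let $v\in U'\cap\bar C$ be nonzero. Since $U'^\perp=U'$, Lemma \ref{conormal} gives $v^2\in N_y$. By \eqref{Nu},
\begin{equation}\label{square}
2\dv v\geq\dv u .
\end{equation}
We show that $v$ is proportional to $u$.

If $p$ is odd, then $\dv u$ is reduced. So $\dv v\geq\dv u$, and $v/u$ is constant.

Let $p=2$ and $\dv u=2\Theta$, with $\Theta$ reduced. First take $U'=D$. Then $v$ is exact, so $\dv v=2\Theta_v$ for an effective divisor $\Theta_v$. By \eqref{square} we have $2\Theta_v\geq\Theta$. Hence $\Theta_v\geq\Theta$, and $v/u$ is constant. Thus every exact holomorphic differential on a general fibre is proportional to $u$.

For arbitrary $U'$, inequality \eqref{square} gives $v=\phi u$ with $\dv\phi\geq-\Theta$. The differential $\phi^2u$ is then holomorphic and exact. So $\phi$ is constant.
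\end{proof}

\subsection{Proof of Theorem \ref{prankthm}}
Proposition \ref{lagr} for $U'=D$ shows that the generic $a$-number is at most $1$. It is at least $1$, since $f<g$.

Apply Section \ref{sequence} to $Z$, with $r=g$ and with $L$ a Lagrangian complement of $C$ in $H$. By (F1), all the spaces $U_s$ are Lagrangian. We claim that
$$
e_s\leq s-1\qquad\text{for all }s\geq1 .
$$
For $s=1$ this follows from Lemma \ref{seqlem}(a), since $U_0\cap\bar C=0$. Suppose that it holds for some $s$. Then $U_s$ is flat by Lemma \ref{seqlem}(b). It extends to a flat Lagrangian subbundle over a dense open subset of $Z$, so $\dim(U_s\cap\bar C)\leq1$ by Proposition \ref{lagr}. Lemma \ref{seqlem}(a) now gives $e_{s+1}\leq s$, which proves the claim.

By \eqref{upper}, the generic slopes satisfy
$$
\la_{f+1}+\dots+\la_g\leq1 .
$$
These $c$ slopes lie in $(0,\frac12]$, because the $p$-rank is $f$ and $\la_i+\la_{2g+1-i}=1$. Recall that the product of any slope with its multiplicity is an integer.

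Suppose that $\la_{f+1}<\frac12$. All copies of this slope occur among the first $g$ slopes, and their sum is a positive integer. Hence their sum is $1$, there are exactly $c$ of them, and $\la_{f+1}=1/c$. Otherwise all $c$ slopes equal $\frac12$, and $c\leq2$. In both cases we obtain \eqref{slopes}. \qed

\section{Abelian covers}

\subsection{The generic polygon}
Let $Y\to X$ be a connected $G$-cover, and let $g_0$ be the genus of $X$. Near a marked point $x_i$ with local coordinate $t$, the $\chi$-eigenfunctions on $Y$ are generated by $t^{\alpha_i(\chi)}$ with $0\leq\alpha_i(\chi)<1$. The Riemann--Roch theorem gives $\ell(1)=g_0$ and
$$
\ell(\chi)=g_0-1+\sum_{i=1}^n\alpha_i(\chi)\qquad\text{for }\chi\neq1 .
$$
So the numbers \eqref{mu} depend only on $g_0$, on the ramification data, and on the class of $p$ modulo the exponent of $G$.

\begin{thm}\label{coverthm}
In a versal family of connected $G$-covers with irreducible base, the generic cover satisfies $\la_b(\chi)=\mu_b(\chi)$ for all $\chi$ and $b$.
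\end{thm}

\begin{cor}
The generic $p$-rank is $\sum_\chi\min_t\ell(\chi^{p^t})$.
\end{cor}

This is the bound of \cite{Bou01}, which is therefore attained for every $p$ not dividing $|G|$. The theorem also determines the generic Ekedahl--Oort type. Indeed, by \cite[Theorem 1.3.7]{Moo04}, a $\mu$-ordinary $p$-divisible group with $G$-action over an algebraically closed field is determined up to isomorphism by the numbers $\ell(\chi)$ and the ranks of the $H_\chi$.

\begin{example}
Let $m$ be an odd prime and $p$ a primitive root modulo $m$. Consider the curve $y^m=P(x)$, where $P$ is a generic polynomial of degree $me$. Here $\ell(\chi^j)=je-1$ for $0<j<m$, and $\mu_b=\lfloor b/e\rfloor/(m-1)$. The slopes $0$ and $1$ have multiplicity $(e-1)(m-1)$. Each of the slopes
$$
\frac1{m-1},\ \frac2{m-1},\ \dots,\ \frac{m-2}{m-1}
$$
has multiplicity $e(m-1)$. For $m=7$, $e=1$, $p=3$ we get a curve of genus $15$ with slopes $\frac16,\frac26,\dots,\frac56$, each of multiplicity six.
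\end{example}

\subsection{Proof of Theorem \ref{coverthm}}
Let $Z$ be an affine open subset of the base, so that $\operatorname{codim}Z=0$. Let $U$ be a flat subbundle of rank $r$ in some $\bar H_{\chi'}$. By \eqref{hopf}, one of the spaces $A$ and $B$ is zero. Hence, generically,
\begin{equation}\label{transv}
\dim(U\cap\bar C)=\max\big(0,\,r-\ell(\chi')\big).
\end{equation}

Fix $\chi$ and $r$. In Section \ref{sequence}, choose $L\subset H_\chi$ so that $U_0$ satisfies \eqref{transv}. Then $e_1=\ep_1(r)$ by Lemma \ref{seqlem}(a). Suppose that $e_s=\ep_s(r)$ for some $s\geq1$. Then $U_s$ is flat by Lemma \ref{seqlem}(b), so it satisfies \eqref{transv} with $\chi'=\chi^{p^s}$. By Lemma \ref{seqlem}(a), $e_{s+1}=\ep_{s+1}(r)$.

Thus $e_s/s$ tends to $\ep_\nu(r)/\nu$. By \eqref{upper}, equality holds in \eqref{lower} for every $r$. \qed

\begin{rem}
Commutativity of $G$ is used in Lemma \ref{conormal}, where the product of two nonzero eigenforms of opposite characters is a nonzero invariant form. It cannot be dropped: Raynaud \cite{Ray00} constructed non-ordinary \'etale Galois covers of degree prime to $p$ of generic curves.
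\end{rem}

\section{Polynomial superpotentials and Dwork-type congruences}

\subsection{The polynomials $\T_s(z)$}
We now make the solutions explicit for the curves $Y_z$ given by
$$
y^m=\prod_{i=1}^n(x-z_i)^{a_i},\qquad 0<a_i<m,\qquad \sum_i a_i\equiv0 \mod m .
$$
Here $n\geq3$, $p\nmid m$ and $\gcd(m,a_1,\dots,a_n)=1$. They form a versal family over the space of distinct points $z=(z_1,\dots,z_n)$. Let $q=p^\nu\equiv1 \bmod m$. Everything is defined over $W(\F_q)$. We take for $R$ the $p$-adic completion of $W(\F_q)[z]\big[\prod_{i<j}(z_i-z_j)^{-1}\big]$, with $\sigma(z_i)=z_i^p$.

Fix $0<j<m$, and let $\alpha_i$ be the fractional part of $ja_i/m$. Let $\chi$ be the character of the function
$$
y_\chi=y^j\prod_i(x-z_i)^{-\lfloor ja_i/m\rfloor},\qquad\text{so that}\quad y_\chi^m=\prod_i(x-z_i)^{m\alpha_i}.
$$
Put $r=\ell(\chi)=\sum_i\alpha_i-1$ and $E=\ep_\nu(r)$, and assume that $r\geq1$. Define
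$$
\Phi_s(x,z)=\prod_{i=1}^n(x-z_i)^{(q^s-1)\alpha_i}
$$
and, in analogy with \cite{SV23},
\begin{equation}\label{defT}
\T_s(z)=\coeff_{x_1^{q^s-1}x_2^{2q^s-1}\cdots\, x_r^{rq^s-1}}
\Big(\prod_{a<b}(x_b-x_a)\prod_{b=1}^r\Phi_s(x_b,z)\Big).
\end{equation}
Expanding the Vandermonde determinant, we see that $\T_0=1$ and
\begin{equation}\label{detT}
\T_s(z)=\det\Big(\coeff_{x^{bq^s-a}}\Phi_s(x,z)\Big)_{a,b=1}^r .
\end{equation}

\begin{thm}\label{dworkthm}
Put $\widetilde\T_s=p^{-sE}\,\T_s$.
\begin{enumerate}
\item[(a)] The polynomial $\widetilde\T_s$ has integer coefficients and is nonzero modulo $p$.
\item[(b)] For $s\geq1$,
$$
\frac{\widetilde\T_{s+1}(z)}{\widetilde\T_s(z^q)}\equiv\frac{\widetilde\T_{s}(z)}{\widetilde\T_{s-1}(z^q)}\mod p^s .
$$
\item[(c)] For $z\in\overline\F_p^{\,n}$ with distinct coordinates, equality holds in \eqref{lower} for $Y_z$ if and only if $\widetilde\T_1(z)\neq0$.
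\item[(d)] Suppose in addition that $z\in\F_q^n$ and $\widetilde\T_1(z)\neq0$, and let $\hat z$ be the Teichm\"uller lift of $z$. Then $\lim_{s}\T_{s+1}(\hat z)/\T_s(\hat z)$ is the product of the $r$ eigenvalues of smallest valuation of $F^\nu$ on $H^1_{\rm cris}(Y_z)_\chi$.
\end{enumerate}
\end{thm}

The interior vertices of the polygon \eqref{mu} have abscissas $\ell(\chi^{p^t})$. By convexity, $Y_z$ is therefore $\mu$-ordinary exactly when the polynomials $\widetilde\T_1$ for all $j$ are nonzero at $z$.

\begin{example}
Take $p=2$, $q=4$ and the curve $y^3=(x^3-1)^2$, with $j=1$. Then $r=1$ and $E=1$. At this point
$$
\T_s=(-1)^{M}\binom{2M}{M},\qquad M=(4^s-1)/3 .
$$
The first values are $1,\,-2,\,-252$, and their $2$-adic valuations are $0,1,2$. The ratios $-2$ and $126=-2+2^7$ approximate the Frobenius eigenvalue $-2$ of this supersingular elliptic curve.
\end{example}

\subsection{Ghost classes}
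Cover the formal curve over $R$ by the affine sets $V_0=\{x\neq\infty\}$ and $V_\infty=\{x\neq0\}$. Classes in $H$ are represented by triples $(v;\eta_0,\eta_\infty)$ with $dv=\eta_\infty-\eta_0$, and the image in $Q$ is the class of $v$.

The $\chi$-eigenfunctions are generated by $y_\chi$ on $V_0$ and by $y_\chi x^{-r-1}$ on $V_\infty$. So the functions $\xi_b=y_\chi x^{-b}$, $b=1,\dots,r$, give a basis of $Q_\chi$. Since $\xi_b^{q^s}=y_\chi\Phi_s\,x^{-bq^s}$, formula \eqref{detT} says that
\begin{equation}\label{Twedge}
[\xi_1^{q^s}]\wedge\dots\wedge[\xi_r^{q^s}]=\T_s(z)\;[\xi_1]\wedge\dots\wedge[\xi_r]\qquad\text{in }\We^rQ_\chi .
\end{equation}

\begin{lem}\label{ghost}
There are classes $K_{b,t}\in H_{\chi^{p^t}}$, $t\geq0$, with images $[\xi_b^{p^t}]$ in $Q$, such that
$$
K_{b,t+1}\equiv FK_{b,t}\mod p^{t+1}.
$$
\end{lem}

\begin{proof}
Write $\xi=\xi_b$. The group $G$ acts trivially on $H^1(\Omega)$, and $\chi^{p^t}\neq1$. Hence $\xi^{p^t-1}d\xi=\eta_\infty-\eta_0$ for some eigenforms $\eta_0,\eta_\infty$ on $V_0,V_\infty$. Let $K_{b,t}$ be the class of $(\xi^{p^t};\,p^t\eta_0,\,p^t\eta_\infty)$.

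Choose lifts $\sigma_0,\sigma_\infty$ of Frobenius on $V_0,V_\infty$ which extend $\sigma$. The crystalline Frobenius is given by
$$
(v;\,\omega_0,\,\omega_\infty)\mapsto\big(\sigma_0^*v+h(\omega_\infty);\ \sigma_0^*\omega_0,\ \sigma_\infty^*\omega_\infty\big),
$$
where, in a local coordinate $x$,
$$
h(\gamma\,dx)=\sum_{i\geq1}\frac{(\sigma_\infty^*x-\sigma_0^*x)^i}{i!}\ \sigma_0^*\Big(\frac{\partial^{i-1}\gamma}{\partial x^{i-1}}\Big).
$$
The map $h$ and the pull-back maps on one-forms are divisible by $p$. Also, $\sigma_0^*\xi\equiv\xi^p \bmod p$ implies $\sigma_0^*\xi^{p^t}\equiv\xi^{p^{t+1}}\bmod p^{t+1}$. So the cocycles representing $FK_{b,t}$ and $K_{b,t+1}$ are both congruent to $(\xi^{p^{t+1}};0,0)$ modulo $p^{t+1}$. The complex has no $p$-torsion, so their difference is $p^{t+1}$ times a cocycle.
\end{proof}

Let $\Psi=p^{-E}F^\nu$ on $\We^rH_\chi$. This operator is integral by \eqref{hodge}.

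\begin{lem}\label{wedge}
The elements $W_s=p^{-sE}K_{1,s\nu}\wedge\dots\wedge K_{r,s\nu}$ lie in $\We^rH_\chi$, and
\begin{equation}\label{Wrec}
W_{s+1}\equiv\Psi(W_s)\mod p^{s+1}.
\end{equation}
\end{lem}

\begin{proof}
Let $c_t$ be the number of indices $0\leq i<t$ with $\ell(\chi^{p^i})\geq r$. Then
\begin{equation}\label{epdiff}
\ep_t(a)-\ep_t(a-1)\leq t-c_t\qquad\text{for }1\leq a\leq r .
\end{equation}

We show by induction on $t$ that a wedge product of $a$ of the classes $K_{b,t}$ is divisible by $p^{\ep_t(a)}$. Write $K_{b,t+1}=FK_{b,t}+p^{t+1}v_b$, and expand a wedge product of $a$ such classes. By the induction hypothesis and (F3), a term with $i$ factors $p^{t+1}v_b$ is divisible by $p$ to the power
$$
\ep_{t+1}(a-i)+i(t+1)\ \geq\ \ep_{t+1}(a)+i\,c_{t+1}.
$$
The inequality follows from \eqref{epdiff}. This completes the induction.

Now put $w_t'=p^{-\ep_t(r)}K_{1,t}\wedge\dots\wedge K_{r,t}$. The same estimate gives
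$$
w'_{t+1}\equiv p^{\ep_t(r)-\ep_{t+1}(r)}F w'_t\mod p^{c_{t+1}},
$$
and the operator on the right is integral. For $t\geq s\nu$ we have $c_{t+1}\geq s+1$, because the indices $0,\nu,\dots,s\nu$ are counted. Composing these congruences for $s\nu\leq t<(s+1)\nu$, we get \eqref{Wrec}.
\end{proof}

\subsection{Proof of Theorem \ref{dworkthm}}
Let $\tau:\We^rH_\chi\to\We^rQ_\chi\cong R$ be the projection, written in the basis $[\xi_1]\wedge\dots\wedge[\xi_r]$. By \eqref{Twedge}, $\tau(W_s)=\widetilde\T_s$. So $\widetilde\T_s$ lies in $R$, and hence in $\Z[z]$.

Since $r=\ell(\chi)$, property (F3) gives
\begin{equation}\label{rankone}
\Psi(\ker\tau)\subset p\,\We^rH_\chi .
\end{equation}
Thus only one matrix element of $\Psi$ matters modulo $p$. By \eqref{Wrec}, this element is $\tau\Psi(W_0)\equiv\widetilde\T_1$. The difference $W_s-\widetilde\T_sW_0$ lies in $\ker\tau$, so
\begin{equation}\label{prod}
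\widetilde\T_{s+1}(z)\equiv\widetilde\T_1(z)\,\widetilde\T_s(z^q)\mod p .
\end{equation}

At a geometric point $z$, equality holds in \eqref{lower} if and only if $\Psi$ has a slope equal to $0$, that is, if and only if $\Psi$ is not nilpotent modulo $p$. By \eqref{rankone}, this means that $\widetilde\T_1(z)\neq0$. This proves (c). Theorem \ref{coverthm} now shows that $\widetilde\T_1$ is nonzero modulo $p$, and (a) follows from \eqref{prod}.

Pass to the $p$-adic completion of $R[1/\widetilde\T_1]$. By \eqref{prod}, all $\widetilde\T_s$ are units there. Put
$$
u_s=W_s/\widetilde\T_s,\qquad I_s=\widetilde\T_{s+1}(z)/\widetilde\T_s(z^q).
$$
Then $\tau(u_s)=1$, and \eqref{Wrec} becomes
$$
I_s\,u_{s+1}\equiv\Psi(u_s)\mod p^{s+1}.
$$
Suppose that $u_s\equiv u_{s-1}\bmod p^{s-1}$, which is trivially true for $s=1$. The difference then lies in $p^{s-1}\ker\tau$. By \eqref{rankone}, $\Psi(u_s)\equiv\Psi(u_{s-1})\bmod p^s$, and therefore
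$$
I_s\,u_{s+1}\equiv I_{s-1}\,u_s\mod p^s .
$$
Applying $\tau$ gives $I_s\equiv I_{s-1}\bmod p^s$, and then $u_{s+1}\equiv u_s\bmod p^s$. This proves (b) by induction.

The limits $u=\lim u_s$ and $I=\lim I_s$ satisfy $\Psi(u)=Iu$. At the point $\hat z$ the operator $\Psi$ is linear, and $I(\hat z)$ is a unit eigenvalue. It is the only one, because $\Psi$ has rank one modulo $p$. The eigenvalues of $p^E\Psi$ are the products of $r$ eigenvalues of $F^\nu$ on $H_\chi$. Hence $p^EI(\hat z)$ is the product with the smallest valuation. Since $\hat z^q=\hat z$, this proves (d). \qed

\begin{thebibliography}{LMPT22}

\bibitem[AP14]{AP14} J.~Achter, R.~Pries, {\it Generic Newton polygons for curves of given $p$-rank}, in: Algebraic curves and finite fields, Radon Ser. Comput. Appl. Math. 16, De Gruyter, 2014.

\bibitem[BO78]{BO78} P.~Berthelot, A.~Ogus, {\it Notes on crystalline cohomology}, Princeton University Press, 1978.

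\bibitem[BR11]{BR11} J.~Bertin, M.~Romagny, {\it Champs de Hurwitz}, M\'em. Soc. Math. Fr. 125--126 (2011).

\bibitem[BV21]{BV21} F.~Beukers, M.~Vlasenko, {\it Dwork crystals I}, Int. Math. Res. Not. (2021).

\bibitem[Bou01]{Bou01} I.~Bouw, {\it The $p$-rank of ramified covers of curves}, Compositio Math. 126 (2001), 295--322.

\bibitem[EP13]{EP13} A.~Elkin, R.~Pries, {\it Ekedahl--Oort strata of hyperelliptic curves in characteristic $2$}, Algebra Number Theory 7 (2013), 507--532.

\bibitem[FvdG04]{FvdG04} C.~Faber, G.~van der Geer, {\it Complete subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math. 573 (2004), 117--137.

\bibitem[GP05]{GP05} D.~Glass, R.~Pries, {\it Hyperelliptic curves with prescribed $p$-torsion}, Manuscripta Math. 117 (2005), 299--317.

\bibitem[GN17]{GN17} W.~Goldring, M.-H.~Nicole, {\it The $\mu$-ordinary Hasse invariant of unitary Shimura varieties}, J. Reine Angew. Math. 728 (2017), 137--151.

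\bibitem[Igu58]{Igu58} J.~Igusa, {\it Class number of a definite quaternion with prime discriminant}, Proc. Nat. Acad. Sci. USA 44 (1958), 312--314.

\bibitem[Kat72]{Kat72} N.~Katz, {\it Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972), 1--118.

\bibitem[Kat79]{Kat79} N.~Katz, {\it Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979), 113--163.

\bibitem[Kat85]{Kat85} N.~Katz, {\it Internal reconstruction of unit-root $F$-crystals via expansion-coefficients}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 245--285.

\bibitem[KO68]{KO68} N.~Katz, T.~Oda, {\it On the differentiation of de Rham cohomology classes with respect to parameters}, J. Math. Kyoto Univ. 8 (1968), 199--213.

\bibitem[LMPT22]{LMPT22} W.~Li, E.~Mantovan, R.~Pries, Y.~Tang, {\it Newton polygon stratification of the Torelli locus in unitary Shimura varieties}, Int. Math. Res. Not. (2022).

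\bibitem[LMS24]{LMS24} Y.~Lin, E.~Mantovan, D.~Singal, {\it Abelian covers of $\mathbb P^1$ of $p$-ordinary Ekedahl--Oort type}, Int. Math. Res. Not. (2024).

\bibitem[McM14]{McM14} C.~McMullen, {\it Moduli spaces of isoperiodic forms on Riemann surfaces}, Duke Math. J. 163 (2014), 2271--2323.

\bibitem[Moo04]{Moo04} B.~Moonen, {\it Serre--Tate theory for moduli spaces of PEL type}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004), 223--269.

\bibitem[Nak83]{Nak83} S.~Nakajima, {\it On generalized Hasse--Witt invariants of an algebraic curve}, Adv. Stud. Pure Math. 2 (1983), 69--88.

\bibitem[Ogu78]{Ogu78} A.~Ogus, {\it Griffiths transversality in crystalline cohomology}, Ann. of Math. 108 (1978), 395--419.

\bibitem[Oor00]{Oor00} F.~Oort, {\it Newton polygons and formal groups: conjectures by Manin and Grothendieck}, Ann. of Math. 152 (2000), 183--206.

\bibitem[Pri09]{Pri09} R.~Pries, {\it The $p$-torsion of curves with large $p$-rank}, Int. J. Number Theory 5 (2009), 1103--1116.

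\bibitem[Pri19]{Pri19} R.~Pries, {\it Current results on Newton polygons of curves}, in: Open problems in arithmetic algebraic geometry, Adv. Lect. Math. 46, International Press, 2019.

\bibitem[Ray00]{Ray00} M.~Raynaud, {\it Rev\^etements des courbes en caract\'eristique $p>0$ et ordinarit\'e}, Compositio Math. 123 (2000), 73--88.

\bibitem[SV23]{SV23} A.~Smirnov, A.~Varchenko, {\it The $p$-adic approximations of vertex functions via $3D$-mirror symmetry}, arXiv preprint, February 2023.

\bibitem[VV24]{VV24} A.~Varchenko, V.~Vologodsky, {\it Finding all solutions to the KZ equations in characteristic $p$}, arXiv preprint, 2024.

\bibitem[VZ24]{VZ24} A.~Varchenko, W.~Zudilin, {\it Congruences for Hasse--Witt matrices and solutions of $p$-adic KZ equations}, Pure Appl. Math. Q. 20 (2024).

\bibitem[Yan21]{Yan21} Y.~Yang, {\it Raynaud--Tamagawa theta divisors and new-ordinariness of ramified coverings of curves}, J. Algebra 587 (2021).

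\end{thebibliography}

\end{document}
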